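\documentclass{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathrm{R}}
\newcommand{\W}{\mathrm{W}}
\newcommand{\ceil}[1]{\lceil #1\rceil}
\newcommand{\floor}[1]{\lfloor #1\rfloor}
\DeclareMathOperator{\dlog}{dlog}

\begin{document}

\title{Kawamata--Viehweg vanishing for Frobenius split varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the Kawamata--Viehweg vanishing theorem, for ample $\Q$-divisors with simple normal crossing fractional part, on smooth Frobenius split varieties of any dimension and any positive characteristic.
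No compatibility between the splitting and the boundary is required.
We deduce it from a criterion for the logarithmic de Rham complex to decompose, which also applies to quasi-$F$-split varieties and to all smooth complete intersections in them.
As an application, we obtain the Grauert--Riemenschneider and Steenbrink vanishing theorems for Frobenius split resolutions carrying a relatively anti-ample effective divisor with simple normal crossing support.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

The Kodaira vanishing theorem is false in characteristic $p>0$ \cite{Ray}.
In the 1980s, Mehta--Ramanathan \cite{MR} found that it does hold on \emph{$F$-split} varieties, that is, varieties $X$ for which $\cO_X\to F_*\cO_X$ has an $\cO_X$-linear retraction.
Birational geometry needs two refinements of Kodaira's theorem: the Kawamata--Viehweg vanishing theorem, which allows $\Q$-divisors, and the Grauert--Riemenschneider vanishing theorem for birational morphisms.
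The argument of Mehta--Ramanathan reaches these only if the splitting is adapted to the boundary or to the exceptional locus.

The two earlier results closest to ours are the following.

\begin{theorem}\label{earlier}
Let $X$ be a smooth variety over a perfect field $k$ of characteristic $p$.
\begin{enumerate}
\item (Mehta--van der Kallen \cite{MvdK}) Let $f\colon X\to S$ be proper and birational. Suppose that $X$ is split by the $(p-1)$-th power of a section of $\omega_X^{-1}$ which vanishes on the exceptional locus of $f$. Then $\R^jf_*\omega_X=0$ for $j>0$.
\item (Petrov \cite{Pet2}) Suppose that $X$ is $F$-split, or more generally quasi-$F$-split. Then $F_*\Omega_X^\bullet\simeq\bigoplus_i\Omega^i_X[-i]$. In particular, Akizuki--Nakano vanishing holds for ample line bundles if $X$ is projective.
\end{enumerate}
\end{theorem}

We are concerned with what happens when nothing relates the splitting to the boundary.

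\begin{question}\label{question}
Let $X$ be a smooth $F$-split variety and let $f\colon X\to S$ be a projective morphism.
Let $A$ be an $f$-ample $\Q$-divisor whose fractional part has simple normal crossing (snc) support.
Do we have
\[
\R^jf_*\omega_X(\ceil{A})=0\qquad(j>0)\,?
\]
\end{question}

The answer is known to be positive if $p>\dim X$.
Indeed, $X$ lifts to $\W_2(k)$ together with its divisors (see \cite{AZ}), so the results of Deligne--Illusie \cite{DI} and Hara \cite{Hara} apply.
This argument does not extend to small $p$, since Petrov \cite{Pet1} showed that the de Rham complex of a liftable variety need not decompose.
There are also vanishing theorems without a bound on $p$, due to Schwede--Smith \cite{SS} and Kawakami--Takamatsu--Tanaka--Witaszek--Yobuko--Yoshikawa \cite{KTTWYY}.
They impose a splitting condition on the pair $(X,\Delta)$, where $\Delta=\ceil{A}-A$.
This is much stronger than a condition on $X$: for instance, if $(X,\Delta)$ is $F$-split, then a multiple of $-(K_X+\Delta)$ is effective.

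We answer Question \ref{question} affirmatively for all $p$ and in all dimensions.
The proof uses the following notion.

\begin{definition}\label{def:thickening}
A \emph{PD thickening} of a $k$-scheme $X$ is a closed immersion of $k$-schemes $X\hookrightarrow T$ together with divided powers on its ideal $J$.
Every section of $J$ has vanishing $p$-th power, so there is a ring homomorphism
\[
\varphi\colon\cO_X\to\cO_T;\qquad (a\bmod J)\mapsto a^p.
\]
\begin{enumerate}
\item The thickening is \emph{split} if there is an additive map $\sigma\colon\cO_T\to\cO_X$ with $\sigma(1)=1$ and $\sigma(\varphi(g)a)=g\,\sigma(a)$.
\item Let $X$ be smooth and let $D=\sum_\lambda D_\lambda$ be an snc divisor, where each $D_\lambda$ is smooth. A \emph{PD thickening of $(X,D)$} is a PD thickening $T$ of $X$ together with, for each $\lambda$, a line bundle with a section $(M_\lambda,s_\lambda)$ on $T$ and an isomorphism $(M_\lambda,s_\lambda)|_X\simeq(\cO_X(D_\lambda),1)$.
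\end{enumerate}
\end{definition}

The definition asks for no relation between $\sigma$ and the sections $s_\lambda$.
Our main theorem is as follows.

\begin{theorem}\label{main}
Let $X$ be a smooth algebraic $k$-scheme of pure dimension $n$ and let $D$ be an snc divisor.
Suppose that $(X,D)$ has a split PD thickening.
\begin{enumerate}
\item In the derived category of $\cO_X$-modules, we have
\[
F_*\Omega^\bullet_X(\log D)\simeq\bigoplus_{i=0}^n\Omega^i_X(\log D)[-i].
\]
\item If $X$ is proper, then the logarithmic Hodge--de Rham spectral sequence degenerates at $E_1$.
\item Let $f\colon X\to S$ be projective and let $A$ be an $f$-ample $\Q$-divisor whose fractional part is supported on $D$. Then
\[
\R^jf_*\bigl(\Omega^i_X(\log D)(\ceil{A}-D)\bigr)=0\qquad(i+j>n).
\]
In particular, $\R^jf_*\omega_X(\ceil{A})=0$ for $j>0$.
\end{enumerate}
\end{theorem}

The principle behind (1) is due to Petrov \cite{Pet2}: the de Rham complex decomposes after a suitable pullback, and a splitting descends the decomposition.
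He uses the de Rham stack, and for $D=0$ statement (1) is essentially his argument.
We prove the logarithmic statement with a double complex built from a connection and its $p$-curvature, of the kind used by Ogus--Vologodsky \cite{OV}.
The passage from (1) to (3) follows Hara \cite{Hara}.

We construct split PD thickenings in two situations.
The first construction uses Witt vectors as in \cite{Pet2}, and extends the boundary by Teichm\"uller lifts as in \cite{AZ}.

\begin{corollary}\label{cor:KV}
Let $X$ be a smooth quasi-$F$-split variety.
Then the conclusions of Theorem \ref{main} hold for every snc divisor $D$ on $X$.
In particular, the answer to Question \ref{question} is positive.
\end{corollary}

The second construction shows that split PD thickenings, unlike Frobenius splittings, pass to complete intersections.
Here a \emph{complete intersection} in $Y$ is the zero scheme of sections $f_1,\dots,f_c$ of line bundles on $Y$ which form a regular sequence at each of their common zeros.
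The line bundles are arbitrary.

\begin{corollary}\label{cor:CI}
Let $X$ be a smooth complete intersection of pure dimension in a quasi-$F$-split algebraic $k$-scheme $Y$.
Let $D=\sum_\lambda D_\lambda$ be an snc divisor on $X$, possibly empty, such that each $D_\lambda$ is smooth and is cut out by a section of a line bundle on $Y$.
Then the conclusions of Theorem \ref{main} hold for $(X,D)$.
\end{corollary}

For example, the de Rham complex of every smooth complete intersection in a projective space, a projective toric variety, or a flag variety decomposes.
Such a complete intersection satisfies Kodaira--Akizuki--Nakano vanishing for all of its ample line bundles, whatever its dimension and degree.

Finally, we remove the condition on the splitting in Theorem \ref{earlier}(1) in the normal crossing case.

\begin{corollary}\label{cor:GR}
Let $X$ be a smooth quasi-$F$-split variety of dimension $n$ and let $f\colon X\to S$ be a projective morphism.
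Let $G$ be an effective divisor on $X$ such that $-G$ is $f$-ample, and put $D=G_{\mathrm{red}}$.
\begin{enumerate}
\item If $D$ is snc, then $\R^jf_*\bigl(\Omega^i_X(\log D)(-D)\bigr)=0$ for $i+j>n$. In particular, $\R^jf_*\omega_X=0$ for $j>0$.
\item If the locus where $D$ is not snc has fibers of dimension at most $s$ over $S$, where $s\geq0$, then $\R^jf_*\omega_X=0$ for $j\geq s+2$.
\end{enumerate}
\end{corollary}

Part (1) applies to every projective birational morphism with snc exceptional divisor from $X$ onto a normal $\Q$-factorial variety.
We do not settle whether $\R^jf_*\omega_X=0$ for all $j>0$ when $f$ is an arbitrary projective birational morphism from a smooth $F$-split variety.
One cannot reduce to (1) by blowing up, because blow-ups do not preserve splittings.
Without a splitting of $X$, even the Frobenius-stable part of $\R^jf_*\omega_X$ can be non-zero, by Baudin--Bernasconi--Kawakami \cite{BBK}.

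\subsection*{Conventions}
The letter $k$ denotes a perfect field of characteristic $p>0$, and $F$ denotes the absolute Frobenius.
Algebraic $k$-schemes are separated and of finite type, and a variety is an integral one.
The target $S$ of a projective morphism is always an algebraic $k$-scheme.
Sheaves and cohomology refer to the Zariski topology.
For divided powers we follow \cite{BO}; we write them as $\gamma_m(a)$ or $a^{[m]}$, and $B\langle z_1,\dots,z_c\rangle$ is the PD polynomial algebra over $B$.

\section{Preliminaries}

In this section and the next, $X$ is a smooth algebraic $k$-scheme of pure dimension $n$, and $D=\sum_\lambda D_\lambda$ is an snc divisor with each $D_\lambda$ smooth.
We abbreviate $\Omega^i_X(\log D)$ to $\Omega^i$.

\subsection{Logarithmic de Rham complexes}

A \emph{chart} is an affine open subset $U\subset X$ with an \'etale morphism $(x_1,\dots,x_n)\colon U\to\mathbb{A}^n$ of the following kind: the divisors $D_\lambda$ which meet $U$ are, after renumbering, $D_i=\{x_i=0\}$ for $1\leq i\leq r$, and $x_{r+1},\dots,x_n$ are units.
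Charts cover $X$: at a closed point, complete the equations of the $D_\lambda$ to a regular system of parameters and add $1$ to the remaining parameters.
On a chart, the forms $\dlog x_I=\bigwedge_{i\in I}\dlog x_i$ are a basis of $\Omega^\bullet$.

\begin{lemma}[cf.\ {\cite[Lemma 3.3]{Hara}}]\label{cartier}
\leavevmode
\begin{enumerate}
\item On a chart, $\cH^b(F_*\Omega^\bullet)$ is the free $\cO_X$-module on the classes of $\dlog x_I$ with $|I|=b$.
\item Let $B$ be a divisor supported on $D$ with coefficients in $\{0,\dots,p-1\}$. Then $F_*\Omega^\bullet\to F_*(\Omega^\bullet(B))$ is a quasi-isomorphism.
\end{enumerate}
\end{lemma}

\begin{proof}
We may work on a chart on which $B=\sum_ib_i\operatorname{div}(x_i)$, with $b_i=0$ for $i>r$.
The $\cO_X$-module $F_*\cO_X(B)$ is free on the monomials $x^a$ with $-b_i\leq a_i<p-b_i$.
Hence $F_*(\Omega^\bullet(B))$ is a direct sum of complexes indexed by these $a$.
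The summand indexed by $a$ has basis $\{x^a\dlog x_I\}_I$, and its differential is the exterior product with $\sum_ia_i\dlog x_i$.
It is acyclic unless every $a_i$ is divisible by $p$, which forces $a=0$.
The summand indexed by $0$ has zero differential and is the same for all $B$.
This proves both statements.
\end{proof}

\subsection{Logarithmic products}

Let $T$ be a PD thickening of $(X,D)$.
The schemes $X$ and $T$ have the same underlying space, and we write $T_U$ for the open subscheme of $T$ corresponding to $U\subset X$.
The next lemma is an explicit form of the usual exactification of the diagonal \cite{Kato}.

\begin{lemma}\label{logproduct}
There are a smooth $T$-scheme $P$, a $k$-morphism $q\colon P\to X$, a $T$-morphism $\iota\colon X\to P$ with $q\iota=\mathrm{id}$, and an isomorphism
\begin{equation}\label{forms}
q^*\Omega^1\xrightarrow{\ \sim\ }\Omega^1_{P/T}
\end{equation}
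extending the pullback of regular forms, with the following property.
For each chart $U$, there are units $u_1,\dots,u_n$ on an open neighborhood $P_U$ of $\iota(U)$ such that:
\begin{enumerate}
\item $(u_1,\dots,u_n)\colon P_U\to T_U\times\mathbb{G}_m^n$ is \'etale, and $\iota^*u_i=1$;
\item the map \eqref{forms} sends $\dlog x_i$ to $\dlog u_i$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $P'$ be the scheme over $T\times_kX$ which classifies families of isomorphisms
\[
\mathrm{pr}_1^*M_\lambda\xrightarrow{\ \sim\ }\mathrm{pr}_2^*\cO_X(D_\lambda)
\]
carrying $s_\lambda$ to $1$.
Let $q$ be its projection to $X$.
The isomorphisms in Definition \ref{def:thickening}(2) lift the diagonal $X\to T\times X$ to a morphism $\iota\colon X\to P'$.
For a chart $U$, let $P_U$ be the inverse image of $T_U\times U$, and let $P$ be the union of all the $P_U$.

Fix a chart.
For $i\leq r$, lift the generator $x_i^{-1}$ of $\cO_X(D_i)$ to a generator of $M_i$ on $T_U$.
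In this trivialization $s_i$ is a function $t_i$ lifting $x_i$.
An isomorphism as above is then a unit $u_i$ with $x_i=t_iu_i$.
If $D_\lambda$ does not meet $U$, then the corresponding isomorphism exists and is unique.
For $i>r$, choose any lift $t_i\in\cO_T$ of $x_i$; it is a unit, and we put $u_i=x_i/t_i$.
We obtain
\[
P_U=(T_U\times\mathbb{G}_m^n)\times_{\mathbb{A}^n}U,
\]
where the first factor maps to $\mathbb{A}^n$ by $(t_1u_1,\dots,t_nu_n)$.
This proves (1) and the smoothness of $P$ over $T$.

On $U$, the module $\Omega^1$ is obtained from $\Omega^1_X$ by adjoining generators $\dlog x_i$ ($i\leq r$) with relations $dx_i=x_i\dlog x_i$.
In $\Omega^1_{P/T}$ we have $dx_i=t_i\,du_i=x_i\dlog u_i$ for every $i$.
Thus the pullback of regular forms extends to a map satisfying (2), and this map is an isomorphism by (1).
If $x_i$ and $t_i$ are multiplied by units $v\in\cO_X$ and $w\in\cO_T$, then $u_i$ is multiplied by $v/w$.
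Both $\dlog x_i$ and $\dlog u_i$ then change by $\dlog v$.
Hence the local isomorphisms glue.
\end{proof}

By (2), the induced map $q^*\colon\Omega^\bullet\to q_*\Omega^\bullet_{P/T}$ commutes with the differentials.

\subsection{PD envelopes}

Let $\cP$ be the structure sheaf of the PD envelope of $\iota\colon X\to P$, formed compatibly with the divided powers on $J$.
It is a sheaf of $\cO_P$-algebras on the space $X$, with a canonical integrable connection $\nabla$ relative to $T$.
We use the following standard facts from \cite[\S3, \S6]{BO}.

PD envelopes in characteristic $p$ are unchanged when the ambient scheme is replaced by an \'etale neighborhood.
So Lemma \ref{logproduct}(1) gives, on a chart,
\begin{equation}\label{local}
\cP=\cO_T\langle\eta_1,\dots,\eta_n\rangle,\qquad\eta_i=u_i-1.
\end{equation}
Let $\partial_i$ be the $\cO_T$-linear derivation of $\cP$ with $\partial_i\eta_i^{[m]}=\eta_i^{[m-1]}$ and $\partial_i\eta_j^{[m]}=0$ for $j\neq i$.
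Then
\[
\nabla a=\sum_i\theta_i(a)\dlog u_i,\qquad\theta_i=u_i\partial_i.
\]
The PD Poincar\'e lemma says that
\begin{equation}\label{poincare}
\cO_T\to\bigl(\cP\otimes_{\cO_P}\Omega^\bullet_{P/T},\nabla\bigr)
\end{equation}
is a quasi-isomorphism.

Let $g\in\cO_X$, and let $\tilde g\in\cO_T$ be a local lift.
The element $q^*g-\tilde g$ belongs to the PD ideal of $\cP$, so its $p$-th power is zero.
This means that
\begin{equation}\label{linear}
(q^*g)^p=\varphi(g)\quad\text{in }\cP.
\end{equation}
From now on, $\cO_T$ and $\cP$ are $\cO_X$-algebras through $\varphi$, and $\otimes_\varphi$ denotes the tensor product over $\cO_X$ for this structure.

Recall that the $p$-curvature $\xi\mapsto\nabla_\xi^p-\nabla_{\xi^p}$ is a $p$-linear map from vector fields on $P/T$ to $\cO_P$-linear endomorphisms of $\cP$ \cite[\S5]{Katz}.
By \eqref{forms} and \eqref{linear}, we may view it as an $\cO_P$-linear map
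\[
\psi\colon\cP\to\cP\otimes_{\cO_P}F_P^*\Omega^1_{P/T}=\cP\otimes_\varphi\Omega^1.
\]

\begin{lemma}\label{pcurvature}
On a chart, we have $\psi(a)=\sum_i\partial_i^p(a)\otimes\dlog x_i$.
The operators $\theta_1,\dots,\theta_n,\partial_1^p,\dots,\partial_n^p$ are pairwise commuting $\cO_T$-linear derivations of $\cP$.
\end{lemma}

\begin{proof}
The vector fields dual to the forms $\dlog u_i$ are equal to their own $p$-th powers.
Hence the $i$-th component of $\psi$ is $\theta_i^p-\theta_i$.
The relation $[\partial_i,u_i]=1$ gives
\[
u_i^p\partial_i^p=\theta_i(\theta_i-1)\cdots(\theta_i-p+1)=\theta_i^p-\theta_i,
\]
and $u_i^p=1+\eta_i^p=1$ in $\cP$.
This proves the formula.
The $p$-th power of a derivation is a derivation.
The commutation follows from $[\partial_i^p,u_i]=p\,\partial_i^{p-1}=0$.
\end{proof}

\section{Decomposition and vanishing}

We now turn to Theorem \ref{main}.
The first lemma does not use a splitting.

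\begin{lemma}\label{key}
Let $T$ be a PD thickening of $(X,D)$.
There is a morphism
\[
\rho\colon F_*\Omega^\bullet\to\bigoplus_b(\cO_T\otimes_\varphi\Omega^b)[-b]
\]
in the derived category of $\cO_X$-modules such that, on every chart, $\cH^b(\rho)$ sends the class of $\dlog x_I$ to $1\otimes\dlog x_I$.
\end{lemma}

\begin{proof}
Consider the graded commutative $\cP$-algebra
\[
N=\bigoplus_{a,b}N^{a,b},\qquad N^{a,b}=\bigl(\cP\otimes_{\cO_P}\Omega^a_{P/T}\bigr)\otimes_\varphi\Omega^b,
\]
with $N^{a,b}$ in degree $a+b$.
The de Rham differential of $\cP$ is $\cO_T$-linear, so it induces maps $N^{a,b}\to N^{a+1,b}$.
The map $\psi$ is $\cO_P$-linear, so it induces maps
\[
N^{a,b}\to N^{a,b+1};\qquad h\cdot\omega\cdot\omega'\mapsto\psi(h)\cdot\omega\cdot\omega',
\]
where $h\in\cP$, $\omega\in\Omega^a_{P/T}$ and $\omega'\in\Omega^b$.
Let $\delta$ be the sum of these two operators.

On a chart, $N$ is the exterior algebra over $\cP$ on the elements
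\[
\epsilon_i=\dlog u_i\in N^{1,0},\qquad e_i=1\otimes\dlog x_i\in N^{0,1}.
\]
For a monomial $w$ in these elements, we have
\[
\delta(hw)=\sum_i\bigl(\theta_i(h)\epsilon_i+\partial_i^p(h)e_i\bigr)w.
\]
Lemma \ref{pcurvature} shows that $\delta$ is a graded derivation with $\delta^2=0$.
Thus $N$ is a differential graded $\cO_X$-algebra.

There are two homomorphisms of differential graded $\cO_X$-algebras
\[
F_*\Omega^\bullet\xrightarrow{\ \alpha\ }N\xleftarrow{\ \beta\ }\bigoplus_b(\cO_T\otimes_\varphi\Omega^b)[-b].
\]
The map $\alpha$ is $q^*$, with values in $N^{\bullet,0}$.
It is $\cO_X$-linear by \eqref{linear}.
It commutes with the differentials because $\psi$ is $\cO_P$-linear and $\psi(1)=0$.
The map $\beta$ is induced by $\cO_T\to\cP$, and takes values in $N^{0,\bullet}$.
Filter its source and target by the degree $b$.
This filtration is finite, and on the $b$-th graded piece $\beta$ is the tensor product of \eqref{poincare} with the locally free $\cO_X$-module $\Omega^b$.
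Therefore $\beta$ is a quasi-isomorphism, and we define $\rho=\beta^{-1}\alpha$.

It remains to compute $\rho$ on cohomology sheaves.
On a chart, put
\[
\ell_i=\sum_{m=1}^p(-1)^{m-1}(m-1)!\,\eta_i^{[m]}\in\cP.
\]
Since $\eta_i^p=0$, we have
\[
\partial_i\ell_i=\sum_{m=0}^{p-1}(-\eta_i)^m=u_i^{-1},\qquad\partial_i^p\ell_i=(-1)^{p-1}(p-1)!=-1.
\]
Hence $\delta\ell_i=\epsilon_i-e_i$, so the cocycles $\epsilon_i$ and $e_i$ have the same class.
Taking products, we see that $\alpha(\dlog x_I)$ and $\beta(1\otimes\dlog x_I)$ have the same class for every $I$.
\end{proof}

The second lemma is the argument of \cite[\S3]{Hara}, which we include for completeness.

\begin{lemma}\label{descent}
Suppose that $F_*\Omega^\bullet\simeq\bigoplus_i\Omega^i[-i]$.
Let $f$ and $A$ be as in Theorem \ref{main}(3).
Then $\R^jf_*\bigl(\Omega^i(\floor{A})\bigr)=0$ for $i+j>n$.
\end{lemma}

\begin{proof}
We may assume that $S$ is affine.
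Fix $m>n$ and put
\[
V(A)=\bigoplus_{i+j=m}\mathrm{H}^j\bigl(X,\Omega^i(\floor{A})\bigr).
\]
The divisor $B=\floor{pA}-p\floor{A}$ is supported on $D$ and has coefficients in $\{0,\dots,p-1\}$.
By the assumption and Lemma \ref{cartier}(2), we have
\[
V(A)\simeq\mathbb{H}^m\bigl(X,F_*(\Omega^\bullet(B))\otimes\cO_X(\floor{A})\bigr).
\]
By the projection formula, the $i$-th term of the complex on the right is $F_*\bigl(\Omega^i(\floor{pA})\bigr)$.
The spectral sequence of the stupid filtration therefore shows that $V(pA)=0$ implies $V(A)=0$.

Applying this to $A,pA,p^2A,\dots$, we are reduced to showing that $V(p^eA)=0$ for large $e$.
Choose $d>0$ such that $dA$ is integral, and write $p^e=ld+l'$ with $0\leq l'<d$.
Then $\floor{p^eA}=l\cdot dA+\floor{l'A}$, and the last term takes only finitely many values.
Since $m>n$, only groups $\mathrm{H}^j$ with $j>0$ contribute to $V(p^eA)$.
They are zero for large $e$ by Serre vanishing.
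\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $T$ be a PD thickening of $(X,D)$ with a splitting $\sigma$.
The map $\sigma\colon\cO_T\to\cO_X$ is $\cO_X$-linear, so we can form the composite
\[
F_*\Omega^\bullet\xrightarrow{\ \rho\ }\bigoplus_b(\cO_T\otimes_\varphi\Omega^b)[-b]\xrightarrow{\ \sigma\otimes1\ }\bigoplus_b\Omega^b[-b].
\]
On a chart it sends the class of $\dlog x_I$ to $\dlog x_I$, by Lemma \ref{key} and $\sigma(1)=1$.
By Lemma \ref{cartier}(1), it is an isomorphism on all cohomology sheaves.
This proves (1).

If $X$ is proper, then (1) and the perfectness of $k$ give
\[
\dim_k\mathbb{H}^m(X,\Omega^\bullet)=\sum_{i+j=m}\dim_k\mathrm{H}^j(X,\Omega^i)
\]
for all $m$, which is equivalent to (2).

For a small rational number $\varepsilon>0$, the $\Q$-divisor $A-\varepsilon D$ is $f$-ample, its fractional part is supported on $D$, and
\begin{equation}\label{perturb}
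\floor{A-\varepsilon D}=\ceil{A}-D.
\end{equation}
So the first statement of (3) follows from Lemma \ref{descent}.
The second is the case $i=n$, since $\Omega^n=\omega_X(D)$.
\end{proof}

\section{Examples}

We give two constructions of split PD thickenings.

\subsection{Quasi-$F$-split schemes}

Following Yobuko \cite{Yob}, an algebraic $k$-scheme $Y$ is called \emph{quasi-$F$-split} if, for some $m\geq1$, there is a $\W_m\cO_Y$-linear map $\tau\colon F_*\W_m\cO_Y\to\cO_Y$ such that $\tau\circ F$ is the restriction $\W_m\cO_Y\to\cO_Y$.
For $m=1$, this says that $Y$ is $F$-split.
Projective spaces, normal toric varieties and flag varieties are $F$-split \cite{BK}.
Calabi--Yau varieties of finite Artin--Mazur height are quasi-$F$-split \cite{Yob}.

\begin{lemma}\label{witt}
A quasi-$F$-split algebraic $k$-scheme $Y$ has a split PD thickening $T$ such that every line bundle with a section on $Y$ extends to $T$.
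\end{lemma}

\begin{proof}
Let $m$ and $\tau$ be as above, and put $T=(Y,\W_m\cO_Y/p)$.
This is a scheme over $\W_m(k)/p=k$.
The kernel of $\W_m\cO_Y\to\cO_Y$ has canonical divided powers, and they satisfy $\gamma_l(pa)=(p^l/l!)\,a^l$ \cite[0.1.4]{Ill}.
Since $p^l/l!\in p\mathbb{Z}_p$ for $l\geq1$, they descend to the ideal of $Y$ in $T$.

The map $\tau$ kills $p\W_m\cO_Y$, so it induces $\sigma\colon\cO_T\to\cO_Y$ with $\sigma(1)=1$.
Let $[g]$ denote the Teichm\"uller lift of $g\in\cO_Y$.
Then $\varphi(g)=[g]^p=F([g])$, and the linearity of $\tau$ gives $\sigma(\varphi(g)a)=g\,\sigma(a)$.
Thus $T$ is split.

A line bundle with a section on $Y$ is given by a cocycle of units $v_{\alpha\beta}$ and by functions $g_\alpha$ with $g_\alpha=v_{\alpha\beta}g_\beta$.
The Teichm\"uller lift is multiplicative, so $[v_{\alpha\beta}]$ and $[g_\alpha]$ define an extension to $T$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:KV}]
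Let $D_\lambda$ be the irreducible components of $D$.
By Lemma \ref{witt}, all the pairs $(\cO_X(D_\lambda),1)$ extend to one split PD thickening of $X$.
Hence Theorem \ref{main} applies.
\end{proof}

\subsection{Complete intersections}

The Frobenius neighborhood of a closed subscheme carries no natural divided powers in general.
It does when the subscheme is given as a complete intersection.

\begin{lemma}\label{ci}
Let $T$ be a PD thickening of an algebraic $k$-scheme $Y$, with ideal $J$.
Let $t_1,\dots,t_c$ be sections of line bundles on $T$ whose restrictions $f_1,\dots,f_c$ to $Y$ define a complete intersection $X\subset Y$.
Let $T'\subset T$ be the zero scheme of $t_1^p,\dots,t_c^p$.
\begin{enumerate}
\item The ideal of $X$ in $T'$ has unique divided powers which are compatible with those on $J$ and satisfy $\gamma_m(t_j)=0$ for all $j$ and all $m\geq p$, in any local trivialization.
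\item If $T$ is split, then $T'$ is a split PD thickening of $X$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The ideal of $X$ in $T'$ is locally generated by the images of $J$ and of the $t_j$.
Divided powers are determined by their values on generators, and $\gamma_m(t_j)=t_j^m/m!$ for $m<p$.
This proves uniqueness.
The condition on $t_j$ does not depend on the trivialization, because $\gamma_m(vt_j)=v^m\gamma_m(t_j)$.
It therefore suffices to prove existence locally.
So we may assume that $T=\operatorname{Spec}B$, that the $t_j$ are elements of $B$, and that the relations among $f_1,\dots,f_c$ in $B/J$ are generated by the Koszul relations.

The ideal of $B\langle z_1,\dots,z_c\rangle$ generated by $J$ and the $z_j^{[m]}$ with $m\geq1$ is a PD ideal.
The $z_j^{[m]}$ with $m\geq p$ generate a sub-PD ideal, since $\gamma_l(z_j^{[m]})$ is a multiple of $z_j^{[lm]}$.
Passing to the quotient, we get divided powers on the ideal
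\[
K=JC+(z_1,\dots,z_c)\quad\text{of}\quad C=B[z_1,\dots,z_c]/(z_1^p,\dots,z_c^p)
\]
with $\gamma_m(z_j)=0$ for $m\geq p$.
Put $\mathfrak{b}=(t_1-z_1,\dots,t_c-z_c)\subset C$, so that $C/\mathfrak{b}=B/(t_1^p,\dots,t_c^p)$.

We claim that $\mathfrak{b}\cap K=\mathfrak{b}K$.
Suppose that $\sum_ja_j(t_j-z_j)\in K$.
Reducing modulo $K$, we get a relation $\sum_j\bar a_jf_j=0$ in $C/K=B/J$.
It is a combination of Koszul relations, so it lifts to a combination of Koszul relations among the elements $t_j-z_j$.
After subtracting this lift from $(a_j)_j$, the sum is unchanged and all $a_j$ lie in $K$.
This proves the claim.

The ideal $\mathfrak{b}K$ is a sub-PD ideal of $K$, because $\gamma_m(ba)=b^m\gamma_m(a)$.
By the claim, the divided powers descend to the image of $K$ in $C/\mathfrak{b}$ \cite[Lemma 3.5]{BO}.
This image is the ideal of $X$ in $T'$, and the divided powers have the required properties.

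(2) Let $\sigma$ be a splitting of $T$.
Locally $t_j^p=\varphi(f_j)$, so $\sigma(t_j^pa)=f_j\sigma(a)$ for all $a\in\cO_T$.
Hence $\sigma$ induces a map $\cO_{T'}\to\cO_X$, which is a splitting of $T'$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:CI}]
Let $T$ be the thickening of $Y$ given by Lemma \ref{witt}.
Extend to $T$ the sections defining $X$ and the sections defining the $D_\lambda$.
Applying Lemma \ref{ci} to the former, we get a split PD thickening $T'$ of $X$.
The restrictions of the latter make $T'$ a PD thickening of $(X,D)$.
Now apply Theorem \ref{main}.
\end{proof}

\begin{remark}
Corollary \ref{cor:CI} fails for zero schemes of regular sections of arbitrary vector bundles.
For $p\geq3$, Totaro \cite{Tot} showed that Kodaira vanishing fails on the projective bundle of lines in $F^*\mathcal{S}$, where $\mathcal{S}$ is the tautological subbundle on $\mathrm{Gr}(2,p+2)$.
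This variety is the zero scheme of a regular section of $F^*\mathcal{Q}\boxtimes\cO(1)$ on the $F$-split variety $\mathrm{Gr}(2,p+2)\times\mathbb{P}^{p+1}$, where $\mathcal{Q}$ is the tautological quotient.
\end{remark}

\section{Relation to Grauert--Riemenschneider vanishing}

To treat birational morphisms, we apply our results to a small negative multiple of an effective divisor.
We first record what remains true when the boundary is not snc.

\begin{lemma}\label{nonsnc}
Let $X$ be a smooth quasi-$F$-split variety and let $f\colon X\to S$ be projective.
Let $D$ be a reduced divisor which is snc outside a closed subset $\Sigma$ of codimension at least $2$.
Suppose that the fibers of $\Sigma\to S$ have dimension at most $s$, where $s\geq0$.
If $A$ is an $f$-ample $\Q$-divisor whose fractional part is supported on $D$, then
\[
\R^jf_*\omega_X(\ceil{A})=0\qquad(j\geq s+2).
\]
\end{lemma}

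\begin{proof}
We may assume that $S$ is affine.
Put $n=\dim X$ and $X^\circ=X\setminus\Sigma$.
Let $\Omega^{[i]}$ be the direct image of $\Omega^i_{X^\circ}(\log D)$ on $X$.
It is coherent, and $\Omega^{[n]}=\omega_X(D)$.
Put $B=\floor{pA}-p\floor{A}$ and consider the complexes
\[
K_1=\bigoplus_i\Omega^{[i]}[-i],\qquad K_2=F_*\bigl(\Omega^{[\bullet]}(B)\bigr).
\]
The open subset $X^\circ$ is quasi-$F$-split.
By Corollary \ref{cor:KV} and Lemma \ref{cartier}(2), the restrictions of $K_1$ and $K_2$ to $X^\circ$ are isomorphic in the derived category.

The category $\mathrm{D}^b_{\mathrm{coh}}(X^\circ)$ is the Verdier quotient of $\mathrm{D}^b_{\mathrm{coh}}(X)$ by the complexes supported on $\Sigma$.
Hence there are morphisms $K_1\leftarrow K\to K_2$ in $\mathrm{D}^b_{\mathrm{coh}}(X)$ which are isomorphisms on $X^\circ$.
We may replace $K$ by $\tau_{\leq n}K$.
The cohomology sheaves of the two cones are then supported on $\Sigma$ and lie in degrees at most $n$.
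After twisting by any line bundle, these cones have no hypercohomology in degrees greater than $n+s$.
Thus, for $m\geq n+s+2$, we have
\[
\bigoplus_{i+j=m}\mathrm{H}^j\bigl(X,\Omega^{[i]}(\floor{A})\bigr)\simeq\mathbb{H}^m\bigl(X,K_2\otimes\cO_X(\floor{A})\bigr).
\]
The terms of the complex on the right are $F_*\bigl(\Omega^{[i]}(\floor{pA})\bigr)$.
So the left hand side vanishes for $A$ if it vanishes for $pA$.
As in Lemma \ref{descent}, iteration and Serre vanishing show that it is zero.
Finally, replace $A$ by $A-\varepsilon D$, use \eqref{perturb}, and take $i=n$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:GR}]
For a small rational number $\varepsilon>0$, the $\Q$-divisor $A=-\varepsilon G$ is $f$-ample, is supported on $D$, and satisfies $\ceil{A}=0$.
So (1) follows from Corollary \ref{cor:KV}.
The non-snc locus of $D$ has codimension at least $2$ because $k$ is perfect, so (2) follows from Lemma \ref{nonsnc}.
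\end{proof}

\begin{remark}
Suppose that $f$ is birational and that $S$ is normal and $\Q$-factorial.
Then there is an effective exceptional divisor $G$ such that $-G$ is $f$-ample \cite[Lemma 2.62]{KM}.
Hence Corollary \ref{cor:GR}(1) applies as soon as the exceptional divisor is snc.
For arbitrary $S$, it applies whenever $f$ is the blow-up of an ideal whose inverse image on $X$ has snc support.
\end{remark}

\end{document}
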